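\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\numberwithin{equation}{section}

\newcommand{\Cox}{\operatorname{Cox}}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\ini}{\operatorname{in}}
\newcommand{\Osh}{{\mathcal O}}
\newcommand{\J}{{\mathcal J}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}

\title[Effective bounds for Cox rings]{\bf Effective bounds for the generators and syzygies of Cox rings of Fano varieties}
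\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

All the linear systems on a projective variety can be assembled into one multigraded algebra. We work over $\cc$ and use the following form of the definition of Hu and Keel~\cite{HK}.

\begin{definition}
Let $X$ be a normal $\qq$-factorial projective variety with $\Cl(X)\cong\zz^r$, and let $D_1,\dots,D_r$ be Weil divisors whose classes form a basis. The {\em Cox ring} of $X$ is
\[
\Cox(X)=\bigoplus_{m\in\zz^r}H^0(X,m_1D_1+\dots+m_rD_r).
\]
\end{definition}

Birkar, Cascini, Hacon and McKernan~\cite{BCHM} proved that this ring is finitely generated for every log Fano variety. A minimal set of homogeneous generators gives a presentation $\Cox(X)=S/I$ over a polynomial ring $S$. The Betti numbers
\[
b_{i,D}=\dim\Tor^S_i(\Cox(X),\cc)_D
\]
count the minimal relations ($i=1$) and the higher syzygies of degree $D$. Describing generators and relations for all Fano varieties is posed as an open problem in~\cite{LV2}. Answers are known for particular classes, such as Del Pezzo surfaces (see~\cite{BP},\cite{SS},\cite{LV},\cite{TVV}) and some blow-ups in higher dimension (see~\cite{SX},\cite{CL}).

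In this paper we bound the degrees of the generators, the relations and all the syzygies, in every dimension and for every Picard number. Let $(X,\Delta)$ be a log Fano pair of dimension $n\geq1$ with $X$ as in Definition~1, and put $L=-(K_X+\Delta)$. Write $D\leq D'$ if $D'-D$ lies in the effective cone. Besides $n$ and $r$, the bound involves three numbers:
\begin{enumerate}
\item the degree $L^n$;
\item the minimum $\alpha$ of $1$ and the alpha invariant of $(X,\Delta)$;
\item the volume $\mu$ of the polytope $\{D\in\Cl(X)_\rr:0\leq D\leq L\}$, where the lattice $\Cl(X)$ has covolume one.
\end{enumerate}

\begin{theorem}\label{thm:main}
Let $N=n+r$ and
\[
C=\frac{2N\,(2rN)^N}{\alpha^{N-1}\,\mu\,L^n}.
\]
\begin{enumerate}
\item $\Cox(X)$ has at most $(1+NC/\alpha)^N$ minimal generators, and their degrees satisfy $D\leq C L$.
\item If $b_{i,D}\neq0$ then $D\leq(i+1)CL$. In particular, $I$ is generated in degrees $D\leq 2CL$.
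\end{enumerate}
\end{theorem}

Only finitely many effective classes satisfy these inequalities. The number $\mu$ can be estimated from any $r$ independent divisors (Lemma~\ref{lem:mu}), so the theorem requires no knowledge of the birational models of $X$. For Fano manifolds we can eliminate $\alpha$, $\mu$ and $r$.

\begin{theorem}\label{thm:smooth}
There is an absolute constant $c$ with the following property. If $X$ is a Fano manifold of dimension $n$ and degree $v=(-K_X)^n$, and $\Delta=0$, then both $C$ and the number of minimal generators of $\Cox(X)$ are at most $\exp\big((2v)^{2^{cn^2}}\big)$. They are also at most $\exp\exp\exp(cn^2)$.
\end{theorem}

The closest earlier results that we know are the following. Cascini and Zhang~\cite{CZ} bound the degrees of generators of some adjoint rings on surfaces and threefolds. Xu and Zhuang~\cite{XZ} prove that log Fano cone singularities are bounded under volume and stability hypotheses. Their proof goes through the boundedness of complements, and Theorem~\ref{thm:small} below can be read as an explicit counterpart for Cox rings. Han, Qi and Zhuang~\cite{HQZ} use local volumes to bound Cartier indices along a minimal model program. In positive characteristic, \cite{FS} obtains effective boundedness of Fano varieties from the $F$-signature. We know of no earlier explicit bound for the generators of Cox rings of Fano varieties of arbitrary dimension and Picard number.

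Finite generation is an input to our proof. The dependence of $C$ on $1/L^n$ is optimal (see Section~\ref{sec:logfano}), but we make no such claim for the other factors. On Del Pezzo surfaces the bound is far weaker than the known presentations.

\section{Syzygies and common zeros}\label{sec:method}

In this section $R$ is a finitely generated normal domain of dimension $N\geq2$, graded by nonnegative rational numbers, with $R_0=\cc$. Let $\fm$ be the ideal generated by the elements of positive degree. The corresponding point $o$ of $W=\Spec R$ is the {\em vertex}.

Fix minimal homogeneous generators $x_1,\dots,x_M$ of $R$ and let $S$ be the polynomial ring on them. Following Laface and Velasco~\cite{LV}, we compute Betti numbers by Koszul homology:
\[
\Tor_i^S(R,\cc)=H_i(x_1,\dots,x_M;R).
\]
The next lemma reduces all degree bounds to a question about common zeros.

\begin{lemma}\label{lem:koszul}
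Suppose that $W$ has rational singularities. Suppose also that for every closed point $z\neq o$ there is a homogeneous $f$ with $f(z)\neq0$ and $0<\deg f\leq\Lambda$. Then every $x_j$ has degree less than $N\Lambda$, and $\Tor_i^S(R,\cc)$ is concentrated in degrees less than $(i+1)N\Lambda$.
\end{lemma}

\begin{proof}
Let $\mathbf y$ be the list of those $x_j$ of degree at most $\Lambda$. By hypothesis the ideal $(\mathbf y)$ is $\fm$-primary, so the modules $H_i(\mathbf y;R)$ have finite length. Since $W$ has rational singularities, $R$ is Cohen--Macaulay and $H^N_\fm(R)$ is concentrated in negative degrees~\cite{W}. The two spectral sequences of the tensor product of the Koszul and \v{C}ech complexes give a graded isomorphism
\[
H_i(\mathbf y;R)\cong H_{i+N}(\mathbf y;H^N_\fm(R)).
\]
Hence $H_i(\mathbf y;R)$ is concentrated in degrees less than $(N+i)\Lambda\leq(i+1)N\Lambda$.

The remaining generators are nonzero in $H_0(\mathbf y;R)=R/(\mathbf y)$, so they have degree less than $N\Lambda$. Add them to the list one at a time. When $x$ is added to a list $\mathbf y'$, there is an exact sequence
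\[
H_i(\mathbf y';R)\rightarrow H_i(\mathbf y',x;R)\rightarrow H_{i-1}(\mathbf y';R)(-\deg x),
\]
so the bound $(i+1)N\Lambda$ is preserved.
\end{proof}

\section{Log Fano pairs}\label{sec:logfano}

We refer to~\cite{KM} for the singularities of pairs.

\begin{definition}
A pair $(X,\Delta)$, with $\Delta$ an effective $\qq$-divisor, is {\em log Fano} if it is klt and $L=-(K_X+\Delta)$ is ample. Its {\em alpha invariant} is the positive number
\[
\sup\{s:(X,\Delta+sG)\text{ is log canonical for all effective }G\sim_\qq L\}.
\]
\end{definition}

From now on $(X,\Delta)$ is as in Theorem~\ref{thm:main}. By~\cite[Corollary 1.3.2]{BCHM}, $\Cox(X)$ is finitely generated. Thus $\Eff(X)\subset\Cl(X)_\rr$ is a pointed rational polyhedral cone, and its rational points are classes of effective $\qq$-divisors. We first choose a grading adapted to $L$.

\begin{lemma}\label{lem:grading}
There is a linear form $\xi:\Cl(X)\rightarrow\qq$, positive on $\Eff(X)\setminus\{0\}$, such that $\xi(L)=1$ and
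\[
D\leq r\,\xi(D)\,L\quad\text{for all }D\in\Eff(X).
\]
\end{lemma}

\begin{proof}
The linear forms $\gamma$ which are nonnegative on $\Eff(X)$ and satisfy $\gamma(L)=1$ form a rational polytope of dimension $r-1$. Let $\xi$ be its centroid. On a convex body of dimension $r-1$, a nonnegative affine function is at most $r$ times its value at the centroid (the Minkowski--Radon inequality). So $\gamma(D)\leq r\xi(D)$ for all such $\gamma$ and all $D\in\Eff(X)$. Both assertions follow by duality.
\end{proof}

\begin{lemma}\label{lem:mu}
Suppose that $P_1,\dots,P_r\in\Cl(X)$ are linearly independent and $-a_jL\leq P_j\leq a_jL$. Then $\mu\geq1/(r!\,a_1\cdots a_r)$.
\end{lemma}

\begin{proof}
The polytope $\{0\leq D\leq L\}$ contains the points $(L\pm P_j/a_j)/2$. Their convex hull has volume $|\det(P_1,\dots,P_r)|/(r!\,a_1\cdots a_r)$.
\end{proof}

{\bf Example.} Let $X=\pp(1,\dots,1,m)$ have dimension $n\geq2$. Let $y$ be the coordinate of weight $m$ and $\Delta=(1-1/m)\{y=0\}$. This pair is a crepant quotient of $\pp^n$, so $\alpha\geq1/(n+1)$. Moreover $L=\Osh(n+1)$, $L^n=(n+1)^n/m$ and $\mu=n+1$. Hence $C$ is at most $m$ times a function of $n$, while the generator $y$ has degree $\frac{m}{n+1}L$. The exponent of $L^n$ in Theorem~\ref{thm:main} is therefore best possible.

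\section{The Cox rings of log Fano pairs}

Let $R=\Cox(X)$ and $W=\Spec R$. We use the following standard facts (see~\cite{EKW} and~\cite[Section 1.6]{ADHL}).
\begin{itemize}
\item $R$ is a factorial domain of dimension $N$. In particular $K_W$ is Cartier.
\item The torus $(\cc^*)^r$ acts on $W$. There is an invariant open set $W^\circ$, with complement of codimension at least two, which is a torsor $p:W^\circ\rightarrow X_{\rm reg}$.
\item If $f\in R_D$ defines the divisor $G$ on $X$, then $f$ defines $p^*G$ on $W^\circ$.
\end{itemize}
We give $R_D$ the degree $\xi(D)$. From now on {\em homogeneous} refers to this grading, and the elements of a single $R_D$ are called {\em multihomogeneous}. For $g\neq0$, $\deg g$ is the largest degree of a homogeneous component of $g$. Define $V$ and $\tau$ by
\[
\dim R_{\leq s}=(V+o(1))\frac{s^N}{N!}\quad(s\rightarrow\infty),\qquad\tau=\frac{\alpha}{r}.
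\]

\begin{lemma}\label{lem:volume}
$V\geq2^{-N}\mu L^n$.
\end{lemma}

\begin{proof}
The classes $D$ with $R_D\neq0$ form a finitely generated monoid, which generates the group $\Cl(X)$ and the cone $\Eff(X)$. Such a monoid contains a translate $P_0+(\Eff(X)\cap\Cl(X))$.

Let $m$ be large and divisible. There are $(\mu+o(1))m^r$ integral classes $P$ with $0\leq P\leq mL$. For each of them, $R_{P_0+P+mL}$ has dimension at least $h^0(X,mL)$ and degree at most $\xi(P_0)+2m$. Comparing leading terms gives $2^NV/N!\geq\mu L^n/n!$.
\end{proof}

For a prime divisor $E$ on a resolution $Y\rightarrow W$, let $A(E)=1+\ord_EK_{Y/W}$ be its log discrepancy. That $W$ is klt is known (see~\cite{B},\cite{GOST},\cite{KO}). We need a quantitative version. As in~\cite{KO}, it comes from lifting Calabi--Yau boundaries to $W$.

\begin{lemma}\label{lem:lc}
For every prime divisor $E$ over $W$ and every nonzero multihomogeneous $f$,
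\[
\tau\ord_Ef\leq A(E)\deg f.
\]
Moreover $A(E)>0$, so $W$ is klt and has rational singularities.
\end{lemma}

\begin{proof}
Let $(X,\Gamma)$ be a log canonical pair with $K_X+\Gamma\sim_\qq0$, and let $\Gamma_W$ be the closure of $p^*\Gamma$. Choose a rational $m$-canonical form $\omega$ on $X$ with divisor $-m\Gamma$. A local trivialization of the torsor gives torus coordinates $\chi_1,\dots,\chi_r$ and a birational map from $W$ to $Z=X\times(\pp^1)^r$. The $m$-canonical form
\[
\Omega=p^*\omega\otimes\Big(\frac{d\chi_1}{\chi_1}\wedge\dots\wedge\frac{d\chi_r}{\chi_r}\Big)^{\otimes m}
\]
does not depend on the trivialization, so its divisor on $W$ is $-m\Gamma_W$. Its divisor on $Z$ is $-m\Gamma_Z$, where $\Gamma_Z$ is the sum of the pullbacks of $\Gamma$ and of the toric boundary of $(\pp^1)^r$. The pair $(Z,\Gamma_Z)$ is proper and log canonical. Therefore
\begin{equation}\label{eq:crepant}
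A(E)-\ord_E\Gamma_W=1+\tfrac1m\ord_E\Omega\geq0.
\end{equation}

We may assume that $\deg f>0$. Let $G$ be the divisor of $f$ on $X$ and put $e=r\deg f$. By Lemma~\ref{lem:grading} there is an effective $G'$ with $G+G'\sim_\qq eL$. For a rational number $0<s<\alpha$ and a general effective $G''\sim_\qq L$ with small coefficients, the boundary
\[
\Gamma=\Delta+\tfrac se(G+G')+(1-s)G''
\]
is log canonical and $K_X+\Gamma\sim_\qq0$. By~\eqref{eq:crepant}, $A(E)\geq\frac se\ord_Ef$. Letting $s$ tend to $\alpha$ proves the inequality, and shows that $A(E)\geq0$.

If $A(E)=0$, then no nonzero multihomogeneous element vanishes on the center of $E$. The center is then not contained in the invariant closed set $W\setminus W^\circ$. Since $W^\circ$ is smooth, this forces $A(E)>0$, a contradiction. Finally, klt singularities are rational~\cite[Theorem 5.22]{KM}.
\end{proof}

\section{The strategy}

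By Lemma~\ref{lem:koszul} we must find, for each closed point $z\neq o$ of $W$, a homogeneous element of small positive degree which does not vanish at $z$. Let $f$ be one of least positive degree. We proceed in two steps.
\begin{enumerate}
\item We move two fat points from the smooth locus of $W$ to $z$ and $o$, and take the initial ideal $\fb$ of the limit. Its colength is known exactly. The minimality of $\deg f$ will show that $f$ lies outside a certain multiplier ideal of $\fb$.
\item This yields a valuation which is large on $\fb$ and small on $f$. It is then small on a space of products $f^ig$ whose dimension is proportional to $\deg f$. Comparing this dimension with the colength of $\fb$ bounds $\deg f$.
\end{enumerate}
These steps borrow ideas from the study of local volumes. Degenerating ideals from smooth to singular points underlies the upper bound of Liu and Xu~\cite{LX}. Initial ideals are used to compare thresholds with colengths in~\cite{DEM}. The count in step (2) is modelled on the properness estimate of Li~\cite{LI}.

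\section{Degenerations of multiplier ideals}

\begin{definition}
For a nonzero ideal $\fa\subset R$ and a rational number $c>0$, the {\em multiplier ideal} $\J(\fa^c)$ consists of the $f\in R$ such that
\[
A(E)+\ord_Ef>c\,\ord_E\fa
\]
for every prime divisor $E$ over $W$. The same definition applies on $W\times T$ for a smooth affine curve $T$.
\end{definition}

The multiplier ideal can be computed on any log resolution. We recall the restriction theorem~\cite[Section 9.5]{LAZ} with its proof, since $W$ is singular.

\begin{lemma}\label{lem:restriction}
Let $0\in T$, and let $\mathfrak A$ be an ideal on $W\times T$ whose restriction $\fa$ to $W\times\{0\}$ is nonzero. Then every element of $\J(\fa^c)$ is the restriction of an element of $\J(\mathfrak A^c)$.
\end{lemma}

\begin{proof}
Let $\pi:Y\rightarrow W\times T$ be a log resolution of $\mathfrak A$ and $H=W\times\{0\}$. Write $\mathfrak A\Osh_Y=\Osh_Y(-F)$ and $\pi^*H=H'+B$, where $H'$ is the strict transform. Put $G=K_{Y/W\times T}-\lfloor cF\rfloor$. Adjunction gives an exact sequence
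\[
0\rightarrow\Osh_Y(G-\pi^*H)\rightarrow\Osh_Y(G-B)\rightarrow\Osh_{H'}(K_{H'/H}-\lfloor cF|_{H'}\rfloor)\rightarrow0.
\]
The first sheaf has no $H^1$, by relative Kawamata--Viehweg vanishing. The global sections of the third are $\J(\fa^c)$. Those of the second lie in $H^0(Y,G)=\J(\mathfrak A^c)$, because $B\geq0$.
\end{proof}

Let $\ini(\fa)$ be the ideal spanned by the top degree components of the elements of $\fa$. It has the same colength as $\fa$. The next lemma holds for any positive rational grading of $R$.

\begin{lemma}\label{lem:initial}
If $f\in\J(\ini(\fa)^c)$ is nonzero and homogeneous, then $f+h\in\J(\fa^c)$ for some $h$ all of whose components have degree less than $\deg f$.
\end{lemma}

\begin{proof}
Rescale the grading to be integral and give a new variable $t$ degree one. Let $\mathfrak A\subset R[t]$ be the homogenization of $\fa$. It restricts to $\ini(\fa)$ at $t=0$. By Lemma~\ref{lem:restriction} there is $F\in\J(\mathfrak A^c)$ with $F|_{t=0}=f$. Since $\J(\mathfrak A^c)$ is homogeneous, we can take $F$ homogeneous.

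Over $t\neq0$, the automorphism $(w,t)\mapsto(t\cdot w,t)$ pulls $\mathfrak A$ back to the constant family $\fa R[t^{\pm1}]$. So $F|_{t=1}$ belongs to $\J(\fa^c)$, and it has the required form.
\end{proof}

\begin{lemma}\label{lem:izumi}
The inequality $\tau\ord_Eg\leq A(E)\deg g$ holds for every nonzero $g\in R$ and every prime divisor $E$ over $W$.
\end{lemma}

\begin{proof}
We may assume that $g$ is not constant. Choose a rational linear form on $\Cl(X)$ which is positive on $\Eff(X)\setminus\{0\}$ and separates the degrees of the multihomogeneous components of $g$. For the resulting grading, the initial ideal of $(g)$ is generated by one component $g_0$.

For our usual grading, $\deg g_0\leq\deg g$. If $c<\tau/\deg g$, then Lemma~\ref{lem:lc} gives $1\in\J((g_0)^c)$. By Lemma~\ref{lem:initial}, $1\in\J((g)^c)$, that is, $A(E)>c\ord_Eg$. Now let $c$ tend to $\tau/\deg g$.
\end{proof}

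\begin{lemma}\label{lem:fat}
For every closed point $z\neq o$ and every $k\geq1$, there is an ideal $\fa_k\subset R$ of colength $2\binom{N+k-1}{N}$ such that all elements of $\J(\fa_k^{N/k})$ vanish at $z$ and at $o$.
\end{lemma}

\begin{proof}
Choose a smooth affine curve $T$ and a morphism $T\rightarrow W\times W$ which sends a point $0$ to $(z,o)$ and all other points to pairs of distinct smooth points. Let $\Sigma_1,\Sigma_2\subset W\times T$ be the graphs of its two components.

Over $T\setminus\{0\}$, the product of the $k$-th powers of their ideals defines a finite flat scheme of degree $2\binom{N+k-1}{N}$. Its scheme-theoretic closure is flat over $T$. The closure is also finite over $T$, since it is supported on $\Sigma_1\cup\Sigma_2$. Let $\mathfrak A$ be its ideal and let $\fa_k$ be the restriction of $\mathfrak A$ to $W\times\{0\}$. Then $\fa_k$ has the stated colength.

Blowing up the generic point of $\Sigma_j$ gives a divisor of log discrepancy $N$, along which $\mathfrak A$ has order $k$. Hence every element of $\J(\mathfrak A^{N/k})$ vanishes on $\Sigma_1\cup\Sigma_2$. Apply Lemma~\ref{lem:restriction}.
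\end{proof}

\section{Sections of small degree}

\begin{theorem}\label{thm:small}
For every closed point $z\neq o$ of $W$ there is a homogeneous $f\in R$ with $f(z)\neq0$ and
\[
0<\deg f\leq\Lambda:=\frac{2N^N}{\tau^{N-1}V}.
\]
\end{theorem}

\begin{proof}
Among the homogeneous elements of positive degree which do not vanish at $z$, choose $f$ of least degree $\lambda$. Let $\fa_k$ be as in Lemma~\ref{lem:fat} and put $\fb_k=\ini(\fa_k)$.

We claim that $f\notin\J(\fb_k^{N/k})$. Otherwise Lemmas~\ref{lem:initial} and~\ref{lem:fat} give an element $f+h$ vanishing at $o$ and $z$, where all components of $h$ have degree less than $\lambda$. Vanishing at $o$ shows that $h$ has no constant term. The other components of $h$ vanish at $z$, by the choice of $\l ambda$. So $f(z)=0$, a contradiction.

Hence there is a prime divisor $E$ over $W$, depending on $k$, such that
\[
A(E)+\ord_Ef\leq\beta:=\tfrac Nk\ord_E\fb_k.
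\]
In particular $0<A(E)\leq\beta$ and $\ord_Ef\leq\beta$.

Choose a graded vector space complement $U$ of $fR$ in $R$, so that $R=\bigoplus_{i\geq0}f^iU$. Consider the graded subspace
\[
Q_k=\bigoplus_{0\leq i<k/N}f^i\,U_{<\tau(k/N-i)}.
\]
Take a nonzero homogeneous element of $Q_k$, and let $i$ be the least index for which it has a nonzero summand. The element can be written as $f^ig$, where $g$ is homogeneous and $\deg g<\tau(k/N-i)$. By Lemma~\ref{lem:izumi},
\[
\ord_E(f^ig)<i\beta+(k/N-i)\beta=\ord_E\fb_k.
\]
So this element is not in $\fb_k$. Since $Q_k$ and $\fb_k$ are both graded, $Q_k\cap\fb_k=0$, and therefore
\begin{equation}\label{eq:upper}
\dim Q_k\leq2\binom{N+k-1}{N}=(2+o(1))\frac{k^N}{N!}.
\end{equation}

The Hilbert series of $R/fR$ is $1-q^\lambda$ times that of $R$. Comparing their poles at $q=1$ gives
\[
\dim U_{<s}=(\lambda V+o(1))\frac{s^{N-1}}{(N-1)!}.
\]
Summing over $i$, we obtain
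\begin{equation}\label{eq:lower}
\dim Q_k=(\lambda V\tau^{N-1}+o(1))\frac{(k/N)^N}{N!}.
\end{equation}
Letting $k\rightarrow\infty$ in~\eqref{eq:upper} and~\eqref{eq:lower} gives $\lambda V\tau^{N-1}\leq2N^N$.
\end{proof}

\begin{lemma}\label{lem:count}
For all $s\geq0$ we have $\dim R_{\leq s}\leq(1+Ns/\tau)^N$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:izumi} to the exceptional divisor over a smooth point of $W$. A nonzero element of $R_{\leq s}$ vanishes there to order at most $Ns/\tau$. So $R_{\leq s}$ injects into the space of jets of order $\lfloor Ns/\tau\rfloor$ at that point.
\end{proof}

\section{The Picard lattices of Fano manifolds}

In this section $X$ is smooth and $\Delta=0$. Then $\Cl(X)=\Pic(X)=H^2(X,\zz)$, and this group is torsion-free. Constants implied by $O(\cdot)$ are absolute. We use four known results.
\begin{enumerate}
\item For $\ell=n(n+1)(n+2)/2$, the divisor $H=-\ell K_X$ is very ample (\cite{AS} and~\cite[Example 1.8.23]{LAZ}). We put $d=H^n=\ell^nv$.
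\item $v\leq\exp\exp(O(n))$, by~\cite{KMM}.
\item The cone of curves is spanned by a finite set $\mathcal S$ of irreducible curves $B$ with $1\leq L\cdot B\leq n+1$ (see~\cite[Theorem 1.24]{KM}).
\item Suppose that a compact real algebraic set in $\rr^q$ and an algebraic subset of it are defined by at most $t$ polynomials of degree at most $t$, where $t\geq2$. Then the pair has a triangulation with at most $t^{2^{O(q)}}$ simplices~\cite[Theorem 5.43]{BPR}.
\end{enumerate}

\begin{lemma}\label{lem:alpha}
$\alpha\geq1/d$.
\end{lemma}

\begin{proof}
An effective $G\sim_\qq L$ has multiplicity at most $G\cdot H^{n-1}\leq d$ at every point. So $(X,G/d)$ is log canonical.
\end{proof}

\begin{lemma}\label{lem:lattice}
There is an integer $s\leq d^{2^{O(n^2)}}$ such that $r\leq s$ and $\mu\geq2^{-s}/r!$.
\end{lemma}

\begin{proof}
Choose $B_1,\dots,B_r\in\mathcal S$ so that the absolute value $m$ of their determinant in $H_2(X,\zz)/\text{torsion}$ is maximal. By Cramer's rule, the class of every $B\in\mathcal S$ is a combination of the $B_j$ with coefficients in $[-1,1]$.

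If $P\in\Pic(X)_\rr$ satisfies $\sum_j|P\cdot B_j|\leq1/2$, it follows that $L/2+P$ and $L/2-P$ are nef. Thus $0\leq L/2+P\leq L$. These classes $P$ fill a region of volume $1/(r!\,m)$, so $\mu\geq1/(r!\,m)$.

It remains to bound $r$ and $m$. Use sections of $H$ to embed $X$ in $\pp^{2n+1}$ with degree $d$. The curve $\Gamma=\bigcup B_j$ has degree at most $r\ell(n+1)$. Each of $X$ and $\Gamma$ is cut out, as a set, by forms whose degree equals its own.

Identify $\pp^{2n+1}$ with the set of Hermitian projectors of trace one in $\rr^{(2n+2)^2}$. If $F$ is a form of degree $e$, then $|F(x)|^2/|x|^{2e}$ is a polynomial of degree $e$ in the entries of the projector. A sum of such polynomials defines $X$, and another defines $\Gamma$. Applying (4) to $X$ alone gives $r=b_2(X)\leq d^{2^{O(n^2)}}$. Applying it next to $(X,\Gamma)$ gives a triangulation with $s\leq d^{2^{O(n^2)}}$ simplices, and $r\leq s$.

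The cokernel of $H_2(\Gamma,\zz)\rightarrow H_2(X,\zz)$ is a finite group of order at least $m$, and it injects into $H_2(X,\Gamma;\zz)$. The order of the torsion of the latter group divides every nonzero minor of maximal size of the relative boundary map $\partial_3$. Each column of $\partial_3$ has at most four nonzero entries, all equal to $\pm1$. Hadamard's inequality gives $m\leq2^s$.
\end{proof}

\section{A proof of the effective bounds}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:volume} and the equality $\tau=\alpha/r$, the number $\Lambda$ of Theorem~\ref{thm:small} satisfies
\[
rN\Lambda\leq rN\cdot\frac{2N^N\,r^{N-1}\,2^N}{\alpha^{N-1}\mu L^n}=C.
\]
Lemma~\ref{lem:lc} and Theorem~\ref{thm:small} verify the hypotheses of Lemma~\ref{lem:koszul}. We conclude as follows.
\begin{enumerate}
\item The class $D$ of a minimal generator has $\xi(D)<C/r$, so $D\leq CL$ by Lemma~\ref{lem:grading}. By Lemma~\ref{lem:count}, the number of minimal generators is at most
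\[
\dim R_{\leq C/r}\leq(1+NC/\alpha)^N.
\]
\item If $b_{i,D}\neq0$, then $D$ is effective and $\xi(D)<(i+1)C/r$. So $D\leq(i+1)CL$, again by Lemma~\ref{lem:grading}.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:smooth}]
Since $v\geq1$, Lemmas~\ref{lem:alpha} and~\ref{lem:lattice} give
\[
C\leq2N(2rN)^N\,d^{N-1}\,r!\,2^s,\qquad N\leq n+s.
\]
Hence the logarithms of $C$ and of $(1+NC/\alpha)^N$ are at most $d^{2^{O(n^2)}}$. The first bound follows from Theorem~\ref{thm:main} and the estimate $d=\ell^nv\leq(2v)^{O(n^2)}$. The second follows from $v\leq\exp\exp(O(n))$, after enlarging $c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} U. Angehrn and Y.-T. Siu, {\em Effective freeness and point separation for adjoint bundles}, Invent. Math. 122 (1995).

\bibitem{ADHL} I. Arzhantsev, U. Derenthal, J. Hausen and A. Laface, {\em Cox rings}, Cambridge University Press, 2015.

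\bibitem{BPR} S. Basu, R. Pollack and M.-F. Roy, {\em Algorithms in real algebraic geometry}, second edition, Springer, 2006.

\bibitem{BP} V. Batyrev and O. Popov, {\em The Cox ring of a Del Pezzo surface}, in Progr. Math. 226, Birkh\"auser, 2004.

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, {\em Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

\bibitem{B} M. Brown, {\em Singularities of Cox rings of Fano varieties}, J. Math. Pures Appl. 99 (2013).

\bibitem{CZ} P. Cascini and D.-Q. Zhang, {\em Effective finite generation for adjoint rings}, arXiv:1203.5204.

\bibitem{CL} {\em Cluster structures on Cox rings of finite Mukai blow-ups}, arXiv:2612.20750.

\bibitem{DEM} T. de Fernex, L. Ein and M. Musta\c{t}\u{a}, {\em Multiplicities and log canonical threshold}, J. Algebraic Geom. 13 (2004).

\bibitem{FS} {\em Effective boundedness of Fano varieties from global $F$-signature}, arXiv:2612.27458.

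\bibitem{EKW} E. J. Elizondo, K. Kurano and K.-i. Watanabe, {\em The total coordinate ring of a normal projective variety}, J. Algebra 276 (2004).

\bibitem{GOST} Y. Gongyo, S. Okawa, A. Sannai and S. Takagi, {\em Characterization of varieties of Fano type via singularities of Cox rings}, J. Algebraic Geom. 24 (2015).

\bibitem{HQZ} J. Han, L. Qi and Z. Zhuang, {\em Boundedness in general type MMP}, arXiv:2506.20183.

\bibitem{HK} Y. Hu and S. Keel, {\em Mori dream spaces and GIT}, Michigan Math. J. 48 (2000).

\bibitem{KO} Y. Kawamata and S. Okawa, {\em Mori dream spaces of Calabi--Yau type and log canonicity of Cox rings}, J. Reine Angew. Math. 701 (2015).

\bibitem{KMM} J. Koll\'ar, Y. Miyaoka and S. Mori, {\em Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. 36 (1992).

\bibitem{KM} J. Koll\'ar and S. Mori, {\em Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

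\bibitem{LV} A. Laface and M. Velasco, {\em Picard-graded Betti numbers and the defining ideals of Cox rings}, arXiv:0707.3251.

\bibitem{LV2} A. Laface and M. Velasco, {\em A survey on Cox rings}, arXiv:0810.3730.

\bibitem{LAZ} R. Lazarsfeld, {\em Positivity in algebraic geometry I, II}, Springer, 2004.

\bibitem{LI} C. Li, {\em Minimizing normalized volumes of valuations}, Math. Z. 289 (2018).

\bibitem{LX} Y. Liu and C. Xu, {\em K-stability of cubic threefolds}, Duke Math. J. 168 (2019).

\bibitem{SS} V. Serganova and A. Skorobogatov, {\em Del Pezzo surfaces and representation theory}, Algebra Number Theory 1 (2007).

\bibitem{SX} B. Sturmfels and Z. Xu, {\em Sagbi bases of Cox--Nagata rings}, J. Eur. Math. Soc. 12 (2010).

\bibitem{TVV} D. Testa, A. V\'arilly-Alvarado and M. Velasco, {\em Cox rings of degree one del Pezzo surfaces}, Algebra Number Theory 3 (2009).

\bibitem{W} K.-i. Watanabe, {\em Rational singularities with $k^*$-action}, in Commutative algebra (Trento, 1981), Dekker, 1983.

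\bibitem{XZ} C. Xu and Z. Zhuang, {\em Boundedness of log Fano cone singularities and discreteness of local volumes}, arXiv:2404.17134.

\end{thebibliography}

\end{document}
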